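# A short proof of Yuncken's theorem on the BGG complex and the γ-element of SL(3,ℂ)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yuncken turned the Bernstein–Gelfand–Gelfand (BGG) complex of $\mathrm{SL}(3,\mathbb C)$ into an equivariant Fredholm module over the flag variety, and so obtained a model for Kasparov's $\gamma$-element. The analytic core of his proof is a long computation with Gelfand–Tsetlin bases. We replace it by one application of the Cauchy–Schwarz inequality and give a complete proof of the theorem, for the same operator. As a by-product, the construction extends to $\mathrm{SL}(n,\mathbb C)$ and to all simply connected, simply laced complex semisimple groups.

## 1. Introduction

### Notation

Let $G=\mathrm{SL}(3,\mathbb C)=KAN$ with $K=\mathrm{SU}(3)$. Let $\mathbb T\subset K$ be the diagonal torus, $B=\mathbb TAN$ the upper triangular group, and $\mathcal X=G/B=K/\mathbb T$. We write $\alpha_1,\alpha_2$ for the simple roots, $s_1,s_2$ for their reflections, $w_0$ for the longest element of the Weyl group $W$, and $\rho$ for half the sum of the positive roots.

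Put $X_i=E_{i,i+1}$ and $Y_i=E_{i+1,i}$. Let $S_i\cong \mathrm{SU}(2)$ be the corresponding subgroup of $K$. Put $K_i=\mathbb TS_i$, and let $P_i$ be the parabolic subgroup $K_iAN$.

We work on $L^2(K)$. Continuous functions act by multiplication, and $\mathfrak{sl}_3=\mathfrak k_{\mathbb C}$ acts through the right regular representation $R$. Unbounded operators are taken on the span of the matrix coefficients. For a $K_i$-type $\sigma$, let $p_\sigma$ be the $\sigma$-isotypic projection of $R|_{K_i}$. For a weight $\mu$, let $Q_\mu$ be the projection onto
$$H_\mu=\{\xi:\ \xi(kt)=t^{-\mu}\xi(k)\text{ for }t\in\mathbb T\},$$
the space of $L^2$-sections of a line bundle on $\mathcal X$.

Let $\delta(an)=a^{-2\rho}$. Extend functions from $K$ to $G$ by $\xi(kb)=\delta(b)\xi(k)$ for $b\in AN$. Left translation gives a unitary representation $U$ of $G$, namely its action on half-densities on $K=G/AN$. Each $H_\mu$ is invariant and carries a unitary principal series representation. An operator $a$ is *$G$-continuous* if $g\mapsto U(g)aU(g)^{-1}$ is norm continuous. The compact operators are denoted by $\mathbb K$.

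An irreducible $S_i$-module of highest weight $l$ has an orthonormal basis $e_{-l},e_{-l+2},\dots,e_l$ with
$$X_ie_m=\tfrac12\sqrt{(l+1)^2-(m+1)^2}\;e_{m+2},\qquad Y_i=X_i^*. \tag{1}$$
Let $u_i$ be the phase of $X_i$, so that $u_ie_m=e_{m+2}$ for $m<l$ and $u_ie_l=0$. It maps $H_\mu$ to $H_{\mu-\alpha_i}$ and commutes with $U(K)$. For $n>0$ we write $u_i^{-n}$ for $(u_i^*)^n$.

### The theorem

Fix a dominant weight $\lambda$ and put $w\star\lambda=w(\lambda+\rho)-\rho$. Let
$$\mathcal H_\lambda=\bigoplus_{w\in W}H_{w\star\lambda}\subset L^2(K),\qquad q_w=Q_{w\star\lambda},$$
graded by the parity of the length $\ell(w)$. Define an odd self-adjoint operator $T_i$ on $\mathcal H_\lambda$ by
$$T_i=u_i^{\,n}:H_{w\star\lambda}\to H_{s_iw\star\lambda},\qquad n=\langle w(\lambda+\rho),\alpha_i^\vee\rangle. \tag{2}$$
Its blocks are the *normalized BGG operators*.

**Theorem 1** (Yuncken [Y2, §4.4]).

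(a) *There are positive $G$-continuous operators $N_1,N_2$ on $\mathcal H_\lambda$ such that:*

- *$N_1^2+N_2^2=1$, and $N_ip_\sigma$ is compact for every $K_i$-type $\sigma$;*
- *$N_i$ commutes with $U(K)$ and with every $q_w$;*
- *$N_i$ commutes modulo $\mathbb K$ with $T_1$, $T_2$, $C(\mathcal X)$ and $U(G)$.*

(b) *Given any such pair, let $F_\lambda$ be the odd operator whose blocks between an even and an odd summand, in both directions, are given by*
$$
\begin{array}{c|ccc}
 &1&s_1s_2&s_2s_1\\ \hline
s_1&N_1T_1&-N_1N_2\,T_1T_2T_1&-N_2^2\,T_2\\
s_2&N_2T_2&N_1^2\,T_1&N_1N_2\,T_2T_1T_2\\
w_0&0&-N_2T_2&N_1T_1
\end{array}\tag{3}
$$
*Then $F_\lambda$ is $K$-invariant and $G$-continuous, and*
$$F_\lambda-F_\lambda^*,\qquad F_\lambda^2-1,\qquad [F_\lambda,f],\qquad [F_\lambda,U(g)]\tag{4}$$
*are compact for all $f\in C(\mathcal X)$ and $g\in G$. So $F_\lambda$ defines a class $\theta_\lambda\in KK^G(C(\mathcal X),\mathbb C)$.*

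(c) *Let $\iota:\mathbb C\to C(\mathcal X)$ be the unit map and $\pi_\lambda$ the $K$-type of highest weight $\lambda$. Then $[\pi_\lambda]\mapsto\iota^*\theta_\lambda$ is a ring homomorphism $R(K)\to R(G)=KK^G(\mathbb C,\mathbb C)$ that splits the restriction map, and $\iota^*\theta_0=\gamma$.*

### Earlier proofs

Models of $\gamma$ on flag manifolds go back to Kasparov [K1] and Julg–Kasparov [JK] in rank one. In rank two, the difficulty is the interaction of the two fibrations $\mathcal X\to G/P_i$. Let $J_i$ be the hereditary $C^*$-algebra generated by the $K_i$-isotypic projections. Yuncken's proof rests on three facts.

1. *$J_1J_2\subset\mathbb K$.* This is proved in [Y1] by Gelfand–Tsetlin computations. Yuncken later gave a simpler and more general geometric proof [Y3].
2. *$u_1$ is a multiplier of $J_2$, and $u_2$ of $J_1$.* This is the hard step, and it fills the appendix of [Y2]. One compares two Gelfand–Tsetlin bases, approximates the solution of a three-term recurrence by Legendre polynomials, evaluates a limit, and then passes from the trivial $K_2$-type to all types.
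3. *$U(g)$ is a multiplier of $J_i$.* This is proved in [Y2, §3.2] by estimating the Lie algebra action and using a logarithmic cutoff.

The quantum analogue, due to Voigt and Yuncken [VY], also uses Gelfand–Tsetlin bases, and I know of no earlier proof of fact 2 that avoids them. The Heisenberg calculus has not recovered the equivariant class [Go]. For surveys see [Y4] and [GJV, §5.3.4].

### What is new

The main new ingredient is Proposition 3, a bound on an essential norm that is proved by averaging over $K_2$. It gives facts 1 and 2 together, for all types at once. Fact 3 needs no estimate, since it follows from the $G$-equivariance of the fibrations.

The proof of Theorem 1 is Sections 2–4. It uses no Gelfand–Tsetlin bases, special functions or pseudodifferential calculus, and it quotes no result from [Y1–Y4] or [VY]. I keep Yuncken's overall plan: the algebras $J_i$, the comparison with intertwining operators, the use of the technical theorem, and the identification of $\gamma$.

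Section 5 is not needed for Theorem 1. It recovers Yuncken's theorem on longitudinal pseudodifferential operators. It also extends the construction to simply laced groups. The extension to $\mathrm{SL}(n,\mathbb C)$ was proposed in [Y2] and, to my knowledge, has remained open.

### Results quoted

Beyond textbook material we use three classical results. They hold for every simply connected complex semisimple group.

**(A) Kasparov's technical theorem** [K2, §1.4]. Let $G$ act unitarily on a separable Hilbert space. Let $\mathcal B$ be a separable $G$-stable $C^*$-algebra of $G$-continuous operators, and let $I,I'$ be $G$-stable closed ideals of $\mathcal B$ with $II'\subset\mathbb K$. Then there is a $G$-continuous operator $0\le M\le1$ that commutes modulo $\mathbb K$ with $\mathcal B$ and with $G$, and satisfies $MI\subset\mathbb K$ and $(1-M)I'\subset\mathbb K$.

**(B) The $\gamma$-element** [K2, §§3.6, 5.7, 5.9]. The element $\gamma\in R(G)$ is an idempotent, and restriction is a ring isomorphism $\gamma R(G)\to R(K)$. The restriction of $\gamma$ to the amenable group $B$ is $1$. For $x\in R(G)$ one has $1_{C(G/B)}\otimes x=\operatorname{Ind}_B^G\operatorname{Res}_B^Gx$.

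**(C) Bruhat's irreducibility theorem** [Br]. If the stabilizer of $\mu$ in $W$ is trivial, then $H_\mu$ is an irreducible representation of $G$.

## 2. The two fibrations

Fix $i$, enumerate the $K_i$-types, and let $\Pi_n$ be the sum of the first $n$ projections $p_\sigma$. Define $C^*$-algebras of bounded operators on $L^2(K)$ by
$$J_i=\{a:\|a-\Pi_na\Pi_n\|\to0\},\qquad \mathcal A_i=\{a: aJ_i+J_ia\subset J_i\},\qquad \mathcal A=\mathcal A_1\cap\mathcal A_2 .$$
Clearly $\mathbb K\subset J_i$, and $J_ibJ_i\subset J_i$ for every bounded $b$. An operator $a$ lies in $\mathcal A_i$ if and only if $ap_\sigma$ and $a^*p_\sigma$ lie in $J_i$ for every $K_i$-type $\sigma$.

Let $\mathcal C_i$ be the norm closure of the $*$-algebra of integral operators along the cosets $kK_i$:
$$\xi\longmapsto\int_{K_i}c(\,\cdot\,,h)\,\xi(\,\cdot\,h)\,dh,\qquad c\in C(K\times K_i).$$

**Lemma 2.** *The algebra $\mathcal C_i$ is contained in $J_i$, is $G$-stable, and consists of $G$-continuous operators. The operators $f\in C(K)$, $Q_\mu$ and $u_i$ are multipliers of $\mathcal C_i$. These operators and all $U(g)$ lie in $\mathcal A_i$.*

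*Proof.* Every kernel $c$ is a uniform limit of sums of kernels $f(k)\psi(h)$, with $\psi$ a matrix coefficient of $K_i$. So the $\Pi_n$, which lie in $\mathcal C_i$, form an approximate unit for it, and $\mathcal C_i\subset J_i$.

Functions clearly multiply $\mathcal C_i$. So do $Q_\mu$ and $u_i$, because their products with $\Pi_n$ are convolutions by continuous functions on $K_i$. Since $p_\sigma\in\mathcal C_i$, every multiplier of $\mathcal C_i$ lies in $\mathcal A_i$.

The cosets $kK_i$ are the fibres of the $G$-map $G/AN\to G/P_i$. By a change of variables, conjugation by $U(g)$ turns a continuous kernel along the fibres into another one, which depends continuously on $g$. Hence $\mathcal C_i$ is $G$-stable and its elements are $G$-continuous. Finally,
$$U(g)p_\sigma=\big(U(g)p_\sigma U(g)^{-1}\big)\,U(g)\,p_\sigma\in J_i\,U(g)\,J_i\subset J_i.\qquad\square$$

We next attach symbols to left-invariant operators in the usual way. Let $Z_1,\dots,Z_8$ be an orthonormal basis of the traceless Hermitian matrices for the trace form, and let $\Sigma$ be the unit sphere of that space. Put $\Lambda=(1+\sum Z_a^2)^{1/2}$. This operator is a scalar on each Peter–Weyl block, and the scalars tend to infinity. So $\Lambda$ commutes with $R$, and $\Lambda^{-1}$ is compact.

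The self-adjoint contractions $Z_a\Lambda^{-1}$ satisfy
$$[Z_a\Lambda^{-1},Z_b\Lambda^{-1}]=[Z_a,Z_b]\Lambda^{-2}\in\mathbb K,\qquad \sum_a(Z_a\Lambda^{-1})^2=1-\Lambda^{-2}.$$
They therefore define a unital $*$-homomorphism $\operatorname{Op}$ from $C(\Sigma)$ to the Calkin algebra. For $Z\in\mathfrak{sl}_3$, it sends the function $y\mapsto\operatorname{tr}(Zy)$ to $Z\Lambda^{-1}$. Checking on these generators gives
$$R(h)^{-1}\operatorname{Op}(f)R(h)=\operatorname{Op}(f\circ\operatorname{Ad}h)\qquad(h\in K).$$

Let $\Sigma'\subset\Sigma$ be the set of $y$ with $\operatorname{tr}(Zy)=0$ for all $Z\in\mathfrak k_2$. It consists of the matrices
$$y=\begin{pmatrix}0&v^*\\ v&0\end{pmatrix},\qquad v=(y_{21},y_{31})^t\in\mathbb C^2,\quad 2|v|^2=1 .$$
So $\Sigma'$ is a 3-sphere on which $K_2$ acts transitively. Give it the invariant probability measure.

**Proposition 3.** *For every $K_2$-type $\sigma$ and every $f\in C(\Sigma)$, in the Calkin algebra,*
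$$\|\operatorname{Op}(f)\,p_\sigma\|\le(\dim\sigma)\,\|f\|_{L^2(\Sigma')}.$$

*Proof.* For $Z\in\mathfrak k_2$ the operator $Zp_\sigma$ is bounded, so $Z\Lambda^{-1}p_\sigma$ is compact. Thus the closed ideal $\{f:\operatorname{Op}(f)p_\sigma=0\}$ of $C(\Sigma)$ contains functions whose common zero set is $\Sigma'$. Hence $\operatorname{Op}(f)p_\sigma$ depends only on $f|_{\Sigma'}$.

Let $d$ and $\chi$ be the dimension and character of $\sigma$. The map $h\mapsto R(h)p_\sigma$ is norm continuous on $K_2$, and
$$\operatorname{Op}(f)p_\sigma=d\int_{K_2}\overline{\chi(h)}\,b(h)\,dh,\qquad b(h)=\operatorname{Op}(f)R(h)p_\sigma .$$
Since $\int|\chi|^2=1$, the Cauchy–Schwarz inequality gives
$$\|\operatorname{Op}(f)p_\sigma\|^2\le d^2\,\Big\|\int_{K_2}b(h)^*b(h)\,dh\Big\|
=d^2\,\Big\|p_\sigma\operatorname{Op}\Big(\int_{K_2}|f|^2\circ\operatorname{Ad}h\;dh\Big)p_\sigma\Big\|.$$
By transitivity, the averaged function equals the constant $\|f\|^2_{L^2(\Sigma')}$ on $\Sigma'$. $\square$

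The phase of the symbol $y_{21}$ of $X_1\Lambda^{-1}$ is discontinuous, but on $\Sigma'$ it is discontinuous only along a circle. An $L^2$ bound allows us to ignore that circle.

**Theorem 4.** *We have $u_1,u_2\in\mathcal A$ and $J_1J_2\subset\mathbb K$. In particular, $J_1$ and $J_2$ are ideals of $\mathcal A$.*

*Proof.* Let $z$ be $X_1\Lambda^{-1}$ or $Y_1\Lambda^{-1}$. Then $z=u|z|$, where $u$ is $u_1$ or $u_1^*$ respectively. For any $K_2$-type $\sigma$, both $z$ and $z^*$ map the range of $p_\sigma$ into the finitely many isotypic spaces whose types occur in $\mathfrak{sl}_3\otimes\sigma$. So $z\in\mathcal A_2$.

Put $\phi_\epsilon(t)=\max(0,1-t/\epsilon)$ and $r_\epsilon=\phi_\epsilon(|z|)$. Then
$$u(1-r_\epsilon)=z\,\max(|z|,\epsilon)^{-1}\in\mathcal A_2. \tag{5}$$
The circle $\{y_{21}=0\}$ has measure zero in $\Sigma'$, so Proposition 3 gives
$$\operatorname{dist}(r_\epsilon p_\sigma,\mathbb K)\le(\dim\sigma)\,\big\|\phi_\epsilon(|y_{21}|)\big\|_{L^2(\Sigma')}\longrightarrow0\qquad(\epsilon\to0). \tag{6}$$
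By (5) and (6), $up_\sigma=u(1-r_\epsilon)p_\sigma+ur_\epsilon p_\sigma$ is at distance zero from $J_2$. Hence $u_1\in\mathcal A_2$. By symmetry $u_2\in\mathcal A_1$, and Lemma 2 gives $u_i\in\mathcal A_i$.

If $\tau$ is a $K_1$-type, then $zp_\tau$ is compact. So are $|z|p_\tau$ and $(1-r_\epsilon)p_\tau$. Thus $p_\tau p_\sigma\equiv p_\tau r_\epsilon p_\sigma$ modulo $\mathbb K$, and (6) shows that $p_\tau p_\sigma$ is compact. This proves $J_1J_2\subset\mathbb K$, and hence also $J_1,J_2\subset\mathcal A$. $\square$

## 3. Relations among the BGG operators

**Lemma 5.** *Let $f\in H_\nu$ be continuous and $n\in\mathbb Z$. Then $(1-u_i^{-n}u_i^n)Q_\mu$ and $[u_i^n,f]Q_\mu$ lie in $\mathcal C_i$.*

*Proof.* A $K_i$-type that meets $H_\mu$ is determined by its highest weight $l$ for $S_i$. The first operator is a multiplier of $\mathcal C_i$ that vanishes on all but finitely many types, so it lies in $\mathcal C_i$.

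For the second, we may assume that $f$ is a finite sum of matrix coefficients and, by the Leibniz rule, that $n=\pm1$. We treat $n=1$. The other case is the same, with $Y_i$ in place of $X_i$.

Let $L$ act by $(l+1)/2$ on the $S_i$-type $l$. Multiplication by $f$ changes $l$ by a bounded amount, so $[L,f]$ is bounded. By (1), $u_iL-X_i$ is bounded on each weight space, and $[X_i,f]$ is multiplication by the function $X_if$. Hence
$$[u_i,f]Q_\mu L=\big([u_iL,f]-u_i[L,f]\big)Q_\mu$$
is bounded. So $[u_i,f]Q_\mu$ is the norm limit of the operators $[u_i,f]Q_\mu\Pi_m$, which lie in $\mathcal C_i$ by Lemma 2. $\square$

The next lemma describes the classical intertwining operators (see [Du, Ch. III]). We include a proof to fix the normalization.

**Lemma 6.**

(a) *If $n=\langle\mu,\alpha_i^\vee\rangle$, then $u_i^n:H_\mu\to H_{s_i\mu}$ is unitary and $G$-equivariant.*

(b) *Let $\mu$ be regular, with $a=\langle\mu,\alpha_1^\vee\rangle>0$ and $b=\langle\mu,\alpha_2^\vee\rangle>0$. Then $u_1^bu_2^{a+b}u_1^a=u_2^au_1^{a+b}u_2^b$ on $H_\mu$.*

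*Proof.* (a) Taking adjoints, we may assume $n\ge0$. The map sends $e_{-n}$ to $e_n$, so it is unitary. Let $\dot s_i=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)\in S_i$. Realizing the $e_m$ as monomials in two variables gives
$$u_i^n=R(\dot s_i)\,\varepsilon\ \text{ on }H_\mu,\qquad\text{where }\varepsilon=(-1)^{(l-n)/2}\text{ on the }S_i\text{-type }l. \tag{7}$$

First consider the group $\mathrm{SL}(2,\mathbb C)$, and drop the index $i$. This group is generated by $\mathrm{SU}(2)$ and the elements $e^{tD}$, where $D=\operatorname{diag}(1,-1)$. For $k\in\mathrm{SU}(2)$ put $y=k^{-1}Dk$. In the left trivialization, the flow of $e^{tD}$ on $\mathrm{SU}(2)$ has as its velocity the $\mathfrak k$-component of $y$ in $\mathfrak k\oplus\mathfrak a\oplus\mathfrak n$, which is $v=\frac12[y,D]$. For the metric $-\operatorname{tr}(ZZ')$ we have $v=\frac12\operatorname{grad}\psi$, where $\psi(k)=\operatorname{tr}(yD)$. So the generator of $U(e^{tD})$ is
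$$-\big(v+\tfrac12\operatorname{div}v\big)=-\tfrac14[\Delta,\psi],$$
where the Laplacian $\Delta$ is a function of $l$.

This generator anticommutes with $R(\dot s)$, because $\psi(k\dot s)=-\psi(k)$. It also anticommutes with $\varepsilon$. Indeed, $\psi$ is a coefficient of the adjoint representation, so it changes $l$ by $0$ or $\pm2$, and the commutator with $\Delta$ removes the part that preserves $l$. By (7), $u^n$ commutes with the generator, and so it is equivariant.

We pass to $G$ by induction in stages. Let $G_i\cong\mathrm{SL}(2,\mathbb C)$ be the complexification of $S_i$, and let $\xi\in H_\mu$ be smooth. For $g\in G$, the function $\xi_g=\xi(g\,\cdot)|_{G_i}$ lies in the space $H_n$ of $G_i$, since $\langle\rho,\alpha_i^\vee\rangle=1$. Put $\eta(g)=(u^n\xi_g)(1)$. The map $\xi\mapsto\eta$ commutes with left translations, and $\eta|_K=u_i^n\xi$.

It remains to check that $\eta(gx)=\delta(x)\eta(g)$ for $x\in AN$. The rank one case gives $\eta(gx)=(u^n\xi_g)(x)$ for $x\in G_i$, which settles $x\in AN\cap G_i$. For $x$ in $\ker\alpha_i\subset A$ or in the unipotent radical of $P_i$, we have $\xi_{gx}=\delta(x)\xi_g$. These subgroups generate $AN$.

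(b) By (a) and (C), the two sides are proportional unitaries. Apply them to a nonzero $\xi\in H_\mu$ lying in an irreducible $R$-submodule for which $-\mu$ is an extremal weight. At each step the vector is extremal, so $l=n$ and $\varepsilon=1$ in (7). The results are $R(\dot s_1\dot s_2\dot s_1)\xi$ and $R(\dot s_2\dot s_1\dot s_2)\xi$, and the two matrix products are equal. $\square$

From now on, operators on a sum of weight spaces are extended by zero to $L^2(K)$.

**Proposition 7.** *The operators $T_i$ lie in $\mathcal A$ and are $G$-continuous. On $\mathcal H_\lambda$, for $f\in C(\mathcal X)$ and $g\in G$,*
$$T_i^2-1,\ \ [T_i,f],\ \ [T_i,U(g)]\ \in J_i,\qquad T_1T_2T_1-T_2T_1T_2\in J_1+J_2 .$$

*Proof.* Lemma 2 and Theorem 4 give $T_i\in\mathcal A$. Lemma 5 gives the first two relations.

Define $T_i'\in\mathcal A$ on $\bigoplus_wH_{w(\lambda+\rho)}$ by the same powers of $u_i$ as in (2). By Lemma 6, the $T_i'$ are $G$-equivariant unitary involutions, and $(T_1'T_2')^3=1$ on $H_{\lambda+\rho}$. Conjugation by $T_i'$ inverts $T_1'T_2'$, and the $T_i'$ permute the summands transitively. So $(T_1'T_2')^3=1$ on every summand.

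By Lemma 5, $\varphi T_i-T_i'\varphi\in\mathcal C_i$ for every continuous $\varphi\in H_\rho$. Take any finite family of continuous $\varphi_a\in H_\rho$ with $\sum|\varphi_a|^2=1$. One example is given by the coordinates of $k\mapsto kv$, for a unit vector $v$ of weight $-\rho$ in a finite-dimensional unitary representation. Then
$$T_i\equiv\sum_a\overline{\varphi_a}\,T_i'\,\varphi_a\pmod{\mathcal C_i}.$$
The right side is $G$-continuous, and so are the elements of $\mathcal C_i$. Hence $T_i$ is $G$-continuous. Conjugating the right side by $U(g)$ only replaces $(\varphi_a)$ by another such family. So $U(g)T_iU(g)^{-1}-T_i\in\mathcal C_i$, which gives the third relation.

Finally, modulo the ideal $J_1+J_2$ of $\mathcal A$,
$$T_1T_2T_1\equiv\sum_a\overline{\varphi_a}\,T_1'T_2'T_1'\,\varphi_a=\sum_a\overline{\varphi_a}\,T_2'T_1'T_2'\,\varphi_a\equiv T_2T_1T_2.\qquad\square$$

## 4. Proof of Theorem 1

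**(a)** Let $\mathcal B$ be the $C^*$-algebra on $\mathcal H_\lambda$ generated by the $G$-conjugates of $C(\mathcal X)$, the $T_i$, the $q_w$, and the $p_\sigma$ for both groups $K_i$. These generators are $G$-continuous and lie in $\mathcal A$. So $\mathcal B$ is separable, and the $I_i=\mathcal B\cap J_i$ are $G$-stable ideals with $I_1I_2\subset\mathbb K$.

Let $M$ be given by (A) for $I_1$ and $I_2$. Replace it by
$$\sum_w\int_Kq_wU(k)MU(k)^{-1}q_w\,dk .$$
This is a compact perturbation, so the conclusions of (A) still hold. Now $M$ also commutes with $U(K)$ and the $q_w$. Put $N_1=M^{1/2}$ and $N_2=(1-M)^{1/2}$.

**(b)** The operator $F_\lambda$ is a polynomial in $K$-invariant, $G$-continuous operators, so it has both properties.

Let $\mathcal D$ be the $C^*$-algebra generated by the $N_i$, $T_i$, $q_w$, $C(\mathcal X)$ and $U(G)$ in the Calkin algebra of $\mathcal H_\lambda$. It suffices to show that the operators (4) vanish in each irreducible representation of $\mathcal D$. Fix one. The $N_i$ are central, so they become scalars $x_i\ge0$ with $x_1^2+x_2^2=1$.

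Since every $N_i\Pi_n$ is compact, we have $N_iJ_i\subset\mathbb K$ and $N_1N_2(J_1+J_2)\subset\mathbb K$. By Proposition 7, whenever $x_i\neq0$ the operator $T_i$ becomes a self-adjoint unitary that commutes with $C(\mathcal X)$ and $U(G)$. In (3), every entry containing $T_i$ also contains $N_i$. So the two commutators in (4) vanish.

If $x_i=1$ for some $i$, then $F_\lambda$ is $\pm T_i$ on each pair of summands $\{w,s_iw\}$. It is therefore a self-adjoint unitary.

Otherwise $x_1x_2\ne0$. Then $T_1,T_2$ satisfy the braid relation and define a unitary representation $w\mapsto T_w$ of $W$. Use $T_w$ to identify the range of $q_1$ with that of $q_w$. Each product of $T_i$'s in (3) becomes the identity, and
$$F_\lambda=\begin{pmatrix}0&O^t\\O&0\end{pmatrix},\qquad O=\begin{pmatrix}x_1&-x_1x_2&-x_2^2\\x_2&x_1^2&x_1x_2\\0&-x_2&x_1\end{pmatrix}.$$
The rows of $O$ are orthonormal, so $F_\lambda$ is again a self-adjoint unitary.

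**(c)** Let $m_\nu(\mu)$ be the multiplicity of the weight $\mu$ in $\pi_\nu$. By Frobenius reciprocity, it is also the multiplicity of $\pi_\nu$ in $H_\mu$. So $\pi_\nu$ occurs in the $K$-index of $F_\lambda$ with multiplicity
$$\sum_w(-1)^{\ell(w)}m_\nu(w\star\lambda)=\sum_w(-1)^{\ell(w)}m_\nu(\lambda+\rho-w^{-1}\rho).$$
This is the coefficient of $e^{\lambda+\rho}$ in $\operatorname{ch}\pi_\nu\cdot\sum_w(-1)^{\ell(w)}e^{w\rho}$. By Weyl's character formula it is $1$ if $\nu=\lambda$ and $0$ otherwise. Hence $\iota^*\theta_\lambda$ restricts to $[\pi_\lambda]\in R(K)$.

By (B), $1_{C(\mathcal X)}\otimes\gamma=\operatorname{Ind}_B^G1=1_{C(\mathcal X)}$. So $\gamma\theta_\lambda=\theta_\lambda$, and $\iota^*\theta_\lambda\in\gamma R(G)$. Therefore $[\pi_\lambda]\mapsto\iota^*\theta_\lambda$ is the inverse of the ring isomorphism $\gamma R(G)\to R(K)$. In particular it sends $1$ to $\gamma$. This completes the proof. $\blacksquare$

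## 5. Two by-products

### Longitudinal pseudodifferential operators

Theorem 1.3 of [Y2] says that $\mathcal A$ contains the translation operators and the longitudinal pseudodifferential operators of order zero. Translation on any homogeneous line bundle is $U(g)$ times a continuous function, so the first statement is in Lemma 2. Here is the second.

**Corollary 8.** *Every classical pseudodifferential operator $H_\mu\to H_\nu$ of order zero along the fibres of $\mathcal X\to G/P_i$ lies in $\mathcal A$.*

*Proof.* We use the standard symbol sequence [MS]: the distance from such an operator to $\mathcal C_i$ is the supremum norm of its principal symbol.

By (1), $u_iQ_\mu$ agrees modulo $\mathcal C_i$ with $X_i(1+Y_iX_i)^{-1/2}Q_\mu$. Since $X_i$ is a Cauchy–Riemann operator on each fibre $\mathbb{CP}^1$, the symbol of this operator is a unit complex coordinate on each cosphere circle.

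Apply Fejér's theorem on these circles. Every continuous symbol is then a uniform limit of symbols of finite sums $\sum_nf_nu_i^nQ_\mu$, with $f_n\in H_{\nu-\mu+n\alpha_i}$ continuous. These sums lie in $\mathcal A$, and so does $\mathcal C_i$. $\square$

### Simply laced groups

**Theorem 9.** *Let $G$ be a simply connected complex semisimple group with simply laced root system, for example $\mathrm{SL}(n,\mathbb C)$. Define $\mathcal H_\lambda$ and $T_1,\dots,T_r$ as in Section 1. Then the operator $F_\lambda$ in (8) below is $K$-invariant and defines a class $\theta_\lambda\in KK^G(C(G/B),\mathbb C)$. Theorem 1(c) holds for these classes.*

*Proof.* Lemmas 2, 5 and 6(a) hold with the same proofs, and so does Lemma 6(b) for each pair of adjacent simple roots. Put $\mathcal A=\bigcap_i\mathcal A_i$.

*Step 1: relations.* We show that $u_i\in\mathcal A_j$ for $i\ne j$. Let $\sigma$ be a $K_j$-type and $E_l$ the projection onto the $S_j$-types greater than $l$. The range of $u_i^{\pm1}p_\sigma$ lies in finitely many weight spaces, so it suffices to show that $\|E_lu_i^{\pm1}p_\sigma\|\to0$.

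If $\alpha_i\perp\alpha_j$, this is clear because $u_i$ commutes with $S_j$. Otherwise $S_i$ and $S_j$ generate a copy of $\mathrm{SU}(3)$, and $p_\sigma$ is dominated by an isotypic projection for $K_j\cap\mathrm{SU}(3)$. Theorem 4 gives the convergence in the regular representation of $\mathrm{SU}(3)$, and hence in all its unitary representations.

The projections $p_\sigma$ also lie in $\mathcal A$. Indeed, if $\sigma$ has highest weight $-\nu$, then
$$p_\sigma=\sum_{0\le m<\dim\sigma}u_j^{-m}(1-u_j^*u_j)Q_\nu u_j^m .$$

The proof of Proposition 7 now applies with the ideals $J_i\cap\mathcal A$. For adjacent roots, apply Lemma 6(b) once in each orbit of $\langle s_i,s_j\rangle$ on $W(\lambda+\rho)$. This gives the braid relation modulo $J_i+J_j$. For orthogonal roots, $T_i$ and $T_j$ commute.

*Step 2: $\bigcap_iJ_i=\mathbb K$.* We follow the idea of [Y3]. For a reduced word $s_{i_1}\cdots s_{i_m}$ of $w_0$, the product map $K_{i_1}\times\dots\times K_{i_m}\to K$ is onto, by the Bruhat decomposition. It is real analytic with connected domain, so by Sard's theorem it is a submersion on a dense open set.

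Let $a\in\bigcap J_i$ and $\epsilon>0$. For $(h_1,\dots,h_m)$ near the identity,
$$\|R(h_1\cdots h_m)a-a\|\le\sum_j\|R(h_j)a-a\|<\epsilon .$$
So $\|R(k)a-a\|<\epsilon$ on a nonempty open subset of $K$. Take a continuous probability density $\psi$ supported there. Then $R(\psi)$ is compact and $\|R(\psi)a-a\|\le\epsilon$. Hence $a$ is compact.

*Step 3: a partition of unity.* Define $\mathcal B$ and $I_i$ as in Section 4. By Step 2, $I_1\cdots I_r\subset\mathbb K$. We claim that whenever $G$-stable ideals of an algebra as in (A) have this property, there are positive $G$-continuous operators $M_i$ with
$$\sum_iM_i=1,\qquad M_iI_i\subset\mathbb K,$$
which commute modulo $\mathbb K$ with each other, with $\mathcal B$ and with $U(G)$.

The case $r=1$ is trivial. For $r>1$, apply (A) to $I_1$ and $\overline{I_2\cdots I_r}$ to get $M_1$, and put $M'=1-M_1$. In $C^*(\mathcal B,M',\mathbb K)$, consider for each $j\ge2$ the ideal generated by $M'I_j$ and $\mathbb K$. These ideals are $G$-stable, and their product lies in $\mathbb K$. Induction gives operators $M_j'$ for them, and we put $M_j=M'^{1/2}M_j'M'^{1/2}$. This proves the claim.

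Averaging as in Section 4, we may also assume that the $M_i$ commute with $U(K)$ and the $q_w$.

*Step 4: the operator.* Write $w\to w'$ if $w'=s_\beta w$ for a positive root $\beta$ and $\ell(w')=\ell(w)+1$. Then $w\rho-w'\rho$ is a positive integer multiple of $\beta$. We use the sign lemma of [BGG, §10]: two elements of $W$ are joined by either zero or two paths $w\to w'\to w''$, and there are signs $\epsilon(w,w')$ whose products along two such paths are always opposite.

For $v\in W$, let $T_v$ be the product of the $T_i$ along a chosen reduced word. For $\nu=\sum n_i\alpha_i$ with $n_i\ge0$, write $M^\nu=M_1^{n_1}\cdots M_r^{n_r}$. Put
$$d=\sum_{w\to w'}\epsilon(w,w')\,M^{w\rho-w'\rho}\,T_{w'w^{-1}}\,q_w,\qquad F_\lambda=\operatorname{sign}(d+d^*). \tag{8}$$

As in Section 4, pass to an irreducible representation modulo $\mathbb K$. The $M_i$ become scalars $x_i\ge0$, and $S=\{i:x_i\ne0\}$ is not empty. By Step 1, the $T_i$ with $i\in S$ define a unitary representation of $W_S=\langle s_i:i\in S\rangle$ that commutes with $C(\mathcal X)$ and $U(G)$. Only terms with $w'w^{-1}\in W_S$ survive in (8), so $d$ commutes with $C(\mathcal X)$ and $U(G)$.

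Consider the $W\times W$ matrices that are block diagonal for the cosets $W_Sw$. The assignment $E_{vw,w}\mapsto T_vq_w$ is a unital $*$-homomorphism on this algebra, and $d$ is the image of
$$d(x)=\sum_{w\to w'}\epsilon(w,w')\,x^{w\rho-w'\rho}\,E_{w',w}.$$
Both paths from $w$ to $w''$ carry the monomial $x^{w\rho-w''\rho}$, so $d(x)^2=0$ for every $x$.

We show that this complex is exact. Choose $i\in S$ and multiply every $x_j$ with $j\ne i$ by $t\ge0$. For $t>0$ this conjugates $d(x)$ by an invertible diagonal matrix. For $t=0$ the complex is a direct sum of isomorphisms $w\to s_iw$, so it is exact. Exactness of a finite-dimensional complex is an open condition, so it holds for small $t>0$ and hence for $t=1$. Therefore $d(x)+d(x)^*$ is invertible.

This holds in every irreducible representation. So $d+d^*$ is Fredholm and commutes modulo $\mathbb K$ with $C(\mathcal X)$ and $U(G)$. It is also odd, self-adjoint, $K$-invariant and $G$-continuous. The sign function is continuous on its spectrum, so $F_\lambda$ is a $K$-invariant Kasparov cycle. The proof of Theorem 1(c) applies unchanged. $\blacksquare$

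The hypothesis that $G$ is simply laced enters only in Step 1. I do not prove the analogue of Theorem 4 for the root systems $B_2$ and $G_2$.

## References

[BGG] I. N. Bernstein, I. M. Gelfand, S. I. Gelfand, *Differential operators on the base affine space and a study of $\mathfrak g$-modules*, in Lie Groups and Their Representations, Halsted, 1975, 21–64.

[Br] F. Bruhat, *Sur les représentations induites des groupes de Lie*, Bull. Soc. Math. France 84 (1956), 97–205.

[Du] M. Duflo, *Représentations irréductibles des groupes semi-simples complexes*, Lecture Notes in Math. 497, Springer, 1975, 26–88.

[GJV] M. P. Gomez Aparicio, P. Julg, A. Valette, *The Baum–Connes conjecture: an extended survey*, arXiv:1905.10081.

[Go] M. Goffeng, *Solving the index problem for (curved) Bernstein–Gelfand–Gelfand sequences*, arXiv:2406.07033.

[JK] P. Julg, G. Kasparov, *Operator K-theory for the group SU(n,1)*, J. Reine Angew. Math. 463 (1995), 99–152.

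[K1] G. Kasparov, *Lorentz groups: K-theory of unitary representations and crossed products*, Dokl. Akad. Nauk SSSR 275 (1984), 541–545.

[K2] G. Kasparov, *Equivariant KK-theory and the Novikov conjecture*, Invent. Math. 91 (1988), 147–201.

[MS] C. C. Moore, C. Schochet, *Global Analysis on Foliated Spaces*, 2nd ed., Cambridge University Press, 2006.

[VY] C. Voigt, R. Yuncken, *Equivariant Fredholm modules for the full quantum flag manifold of $\mathrm{SU}_q(3)$*, Doc. Math. 20 (2015); arXiv:1412.3686.

[Y1] R. Yuncken, *Products of longitudinal pseudodifferential operators on flag varieties*, J. Funct. Anal. 258 (2010); arXiv:0811.2273.

[Y2] R. Yuncken, *The Bernstein–Gelfand–Gelfand complex and Kasparov theory for SL(3,ℂ)*, Adv. Math. 226 (2011); arXiv:0802.2094.

[Y3] R. Yuncken, *Foliation C\*-algebras on multiply fibred manifolds*, J. Funct. Anal. 265 (2013); arXiv:1012.2023.

[Y4] R. Yuncken, *On pseudodifferential operators on filtered and multifiltered manifolds*, habilitation thesis, arXiv:1810.10272.
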